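\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[totalwidth=14cm,totalheight=24cm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\PSL{\mathrm{PSL}}
\def\SU{\mathrm{SU}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\HH{\mathbb{H}}
\def\ZZ{\mathbb{Z}}
\def\Rep{\mathrm{Rep}}
\def\hol{\mathrm{hol}}
\def\tr{\mathrm{Tr}}
\def\Area{\mathrm{Area}}
\def\dist{\mathrm{dist}}
\def\RE{\mathrm{Re}}
\def\th{\vartheta}
\def\e{\varepsilon}
\def\a{\alpha}
\def\pa{\partial}
\def\Bcal{\mathcal{B}}
\def\Ecal{\mathcal{E}}
\def\Fcal{\mathcal{F}}
\def\Ncal{\mathcal{N}}
\def\Rcal{\mathcal{R}}
\def\Ycal{\mathcal{Y}}

\begin{document}

\title[Monodromies of hyperbolic cone metrics]{Generic representations of surface groups in $\PSL_2(\RR)$ are monodromies of hyperbolic metrics with assigned cone angles}
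\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a compact oriented surface and any finite collection of positive angles allowed by the Gauss-Bonnet formula. We prove that almost every representation in $\PSL_2(\RR)$ with the corresponding boundary monodromy and Euler number is the monodromy of a hyperbolic metric with exactly those cone angles. More precisely, the exceptions lie in a countable union of proper algebraic subsets. This answers a question of Mondello for all cone angles and in every genus.
\end{abstract}

\maketitle
\tableofcontents

\setlength{\parindent}{0pt}
\setlength{\parskip}{0.2cm}

\section{Introduction}

A hyperbolic metric with conical points determines a representation in $\PSL_2(\RR)$ of the fundamental group of its smooth locus. The converse problem is to decide which representations arise once the cone angles are assigned. Its analogue for translation surfaces is solved by Haupt's theorem and its refinements \cite{LF} \cite{BJJP}, and the one for complex projective structures by Gallo-Kapovich-Marden \cite{GKM}. In hyperbolic geometry the angles determine the boundary monodromy and the Euler number. We show that, generically, there is no other constraint.

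\subsection{Closed surfaces}

Let $S$ be a compact connected oriented surface of genus $g$. For $g\geq 2$, Goldman \cite{Go88} proved that the representations of $\pi_1(S)$ with Euler number $2g-2$ are the monodromies of hyperbolic metrics. For smaller positive Euler number one must allow branch points, namely conical points of angle in $2\pi\ZZ$. Tan \cite{Tan} found representations that are not realized in this way, and Goldman \cite{Go06} conjectured that all those with dense image are.

After partial results of Mathews \cite{Mat}, Deroin-Tholozan \cite{DT26} realized every representation with Euler number $2g-3$. Faraco \cite{Fa} treated discrete representations. Lin \cite{Lin}, using also the work of March\'e-Wolff \cite{MW}, proved that almost every representation with positive Euler number is the monodromy of some branched hyperbolic metric.

\subsection{Surfaces with conical points}

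\subsubsection{The monodromy map}
Let $P=\{p_1,\dots,p_n\}\subset S$ and $\dot S=S\setminus P$, and fix angles $\th_1,\dots,\th_n>0$ such that
\[
e_\th:=-\chi(\dot S)-\sum_{i=1}^n\frac{\th_i}{2\pi}>0 .
\]
Let $\Rep_\th$ be the space of conjugacy classes of representations $\pi_1(\dot S)\to\PSL_2(\RR)$ with Euler number $e_\th$ whose monodromy about $p_i$ is a rotation of angle $\th_i$. Mondello \cite{Mo} determined its topology. In particular, it is a connected manifold of dimension $6g-6+2n'$, where $n'$ is the number of angles not in $2\pi\ZZ$. The space $\Ycal_\th$ of isotopy classes of hyperbolic metrics with these cone angles has a monodromy map
\[
\hol:\Ycal_\th\longrightarrow\Rep_\th
\]
with open image. In \cite[Questions 2 and 3]{Mo}, Mondello asks for which boundary data the complement of the image has measure zero, and for which it is a countable union of semialgebraic sets with empty interior.

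\subsubsection{Known cases}
If all angles are smaller than $\pi$, then $\hol$ is a diffeomorphism (see \cite{Mo}). The case in which any two angles add up to at most $2\pi$ is announced in \cite{DT26} as forthcoming work of Mondello-Tholozan. The compact components in genus zero are geometrized in \cite{DT19}, \cite{Mo} and \cite{FM}. Lin's theorem concerns angles in $2\pi\ZZ$, and it does not assign them.

\subsubsection{Content of the paper}
Our main result makes no assumption on the genus or on the angles.

\begin{theorem}[Generic representations are monodromies]\label{thm:main}
Let $[\rho]\in\Rep_\th$. Suppose that the numbers $\tr^2\rho(\gamma)$, for $\gamma\in\pi_1(\dot S)$, generate over $\QQ(\cos\th_1,\dots,\cos\th_n)$ a field of transcendence degree $\dim\Rep_\th$. Then $\rho$ is the monodromy of a hyperbolic metric on $S$ with a conical point of angle $\th_i$ at each $p_i$ and no other singularity.
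\end{theorem}

\begin{corollary}[Image of the monodromy map]\label{cor:measure}
For all $\th_1,\dots,\th_n>0$ with $e_\th>0$, the complement of $\hol(\Ycal_\th)$ is contained in a countable union of proper algebraic subsets of $\Rep_\th$. In particular, the image of $\hol$ is open, dense and of full measure.
\end{corollary}

When all angles are multiples of $2\pi$, we obtain a sharper form of Lin's theorem, whose statement is not used in the proof.

\begin{corollary}[Closed surfaces]\label{cor:closed}
Let $g\geq 2$ and $0<e<2g-2$. Outside a countable union of proper algebraic subsets, a representation of $\pi_1(S)$ with Euler number $e$ is the monodromy of a hyperbolic metric with branch points of orders $m_1,\dots,m_n$ for every partition $m_1+\dots+m_n=2g-2-e$. In particular, a single conical point suffices.
\end{corollary}

\begin{remark}
By Tan's examples, the exceptional set can be nonempty. We do not determine it: for Question 3 of \cite{Mo} we prove an inclusion, not an equality. We do not treat cusps or geodesic boundary, nor the questions on surjectivity and ergodicity raised in \cite{Mo}.
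\end{remark}

\subsection{Structure of the paper}

In Section \ref{sec:rep} we reduce the theorem to the existence of a cone metric with arbitrary additional branch points. This existence statement is proven by induction on $3g-3+n$, by studying the closure $\Bcal$ of the set of generic counterexamples.

The difficulty caused by the conical points is that a curve with elliptic monodromy can bound a subsurface of small negative Euler number. In Section \ref{sec:elliptic} we use twist flows to show that, on $\Bcal$, every curve with elliptic monodromy bounds a disk with exactly two marked points. In Section \ref{sec:folded} we minimize the area of equivariant maps over all counterexamples. We replace a minimizing sequence by metrics folded along short circles, and we show that the folds can be removed.

Several ideas come from earlier work. Approximating twist flows by Dehn twists is the method of Goldman-Xia \cite{GX} and March\'e-Wolff \cite{MW}. Degenerating an energy-minimizing sequence and rebuilding a metric from blocks is the strategy of \cite{DT26} and \cite{Lin}. The use of short round folds, and of their number as a complexity, is due to Lin. The surgeries of Section \ref{sec:surgeries} are classical (see \cite{Tan}, \cite{CDF}, \cite{Th}).

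\subsection{Notation}

We write $\HH$ for the hyperbolic plane and $\omega$ for its area form. An {\it elliptic} element is a nontrivial rotation, and its fixed point is its {\it center}.

A {\it curve} is an essential non-peripheral simple closed curve in $\dot S$. Given a representation, we call a curve elliptic or hyperbolic if its monodromy is. The {\it ends} of a subsurface are its boundary curves and its marked points, and its Euler characteristic is computed with the marked points removed. A {\it pair} is a disk, bounded by a curve, that contains exactly two marked points.

\section{Representations and cone metrics}\label{sec:rep}

From now on the monodromy about $p_i$ is a rotation of angle $2\pi r_i$ with $r_i\in(0,1)$. Points with trivial monodromy will reappear only in Proposition \ref{prop:angles}. We put $N=3g-3+n$ and we denote by $\Rcal=\Rcal(S,r,e)$ the space of conjugacy classes of such representations with Euler number $e$.

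\subsection{The Euler number}

We write $e(Y)$ for the Euler number of the restriction of $\rho$ to a subsurface $Y$. By \cite{BIW}, it is continuous in $\rho$, it is additive under gluing, and it vanishes if $\rho|_Y$ fixes a point of $\HH$. Modulo $\ZZ$ it is minus the sum of the rotation numbers of the ends of $Y$, each end being oriented as a counterclockwise loop about a puncture. Conjugation by a reflection changes the sign of Euler numbers and of rotation numbers.

An {\it admissible map} for $\rho$ is a locally Lipschitz $\rho$-equivariant map $u$ from the universal cover of $\dot S$ to $\HH$ which is locally constant over a neighbourhood of $P$. Its area is $\Area(u)=\int_S|u^*\omega|$.

Every isometry $h$ preserves a primitive $\beta_h$ of $\omega$ of norm at most $1$. Up to sign, it is $\sinh s\,dt$ in Fermi coordinates about an axis, $(\cosh s-1)\,d\theta$ in polar coordinates about a center, and $dx/y$ in the parabolic case. By \cite{KM} \cite{BIW},
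\begin{equation}\label{eq:euler}
2\pi e(Y)=\int_Y u^*\omega-\sum_{c\subset\pa Y}\int_c u^*\beta_{\rho(c)} .
\end{equation}
In particular,
\begin{equation}\label{eq:short}
\Big|\,2\pi e(Y)-\int_Y u^*\omega\,\Big|\leq \mathrm{length}(u|_{\pa Y}).
\end{equation}
This also holds, with $e(Y)=0$, for an annulus and for a disk with at most one marked point.

\begin{theorem}[Mondello {\cite[Section 2]{Mo}}, Goldman \cite{Go88} for $n=0$]\label{thm:mondello}
Let $e>0$. Then $\Rcal(S,r,e)$ is nonempty if and only if $-\chi(\dot S)-\sum r_i-e$ is a non-negative integer. In this case it is a connected real-analytic manifold of dimension $2N$.
\end{theorem}

\subsection{Planar subsurfaces}

Let $Y$ have genus zero and $k\geq 3$ ends, all elliptic, with rotation numbers $t_1,\dots,t_k\in(0,1)$. Define the integers
\[
m^+(Y)=k-2-\sum t_j-e(Y),\qquad m^-(Y)=k-2-\sum(1-t_j)+e(Y).
\]
Their sum is $k-4$. If $e(Y)\geq 0$, then $m^+\leq k-3$, and so $m^-\geq -1$. If $e(Y)<0$, then $m^-\geq 0$ by Theorem \ref{thm:mondello}. By symmetry, $m^\pm\geq -1$ in all cases.

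We call $Y$ {\it definite and positive} if $m^-(Y)=-1$, and {\it definite and negative} if $m^+(Y)=-1$. If an elliptic curve divides $Y$ into $Y_1$ and $Y_2$, then $m^\pm(Y)=m^\pm(Y_1)+m^\pm(Y_2)+1$. Hence $Y$ is definite if and only if $Y_1$ and $Y_2$ are definite of the same sign.

\begin{theorem}[Deroin-Tholozan \cite{DT19}, Maret \cite{Mar}]\label{thm:definite}
Suppose $e(Y)\neq 0$. If $Y$ is definite, every curve in $Y$ is elliptic. If $Y$ is not definite, some curve in $Y$ is hyperbolic or parabolic.
\end{theorem}

A pair of pants with elliptic ends is always definite. If its Euler number vanishes, its monodromy fixes a point. Otherwise it is the monodromy of a doubled hyperbolic triangle, oriented according to its sign.

In particular, let $D$ be a pair with marked points $p,q$ and elliptic boundary. Its {\it angle} $\a$ is the rotation number $t$ of its boundary end if $D$ is positive, and $1-t$ if $D$ is negative. Then
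\begin{equation}\label{eq:pair}
|e(D)|=\a_{\max}-\a,\qquad 0<\a\leq\a_{\max}:=|1-r_p-r_q|<1 .
\end{equation}

\subsection{Generic representations}

Let $e\neq 0$ and let $K\subset\RR$ be the real closure of the field generated by the $\cos 2\pi r_i$. The space $\Rcal$ is semialgebraic over $K$ (see \cite{RS}), and finitely many squared traces define a finite-to-one map on it.

\begin{definition}
A point of $\Rcal$ is {\it generic} if its squared traces generate a field of transcendence degree $2N$ over $K$. Equivalently, it lies in no subset of dimension less than $2N$ that is semialgebraic over $K$.
\end{definition}

Since $K$ is countable, the non-generic points form a countable union of proper algebraic subsets.

\begin{lemma}[Properties of generic representations]\label{lemma:generic}
Let $\rho$ be generic.
\begin{itemize}
\item[(a)] The squared traces of the curves of a pants decomposition are algebraically independent over $K$. In particular, every curve is hyperbolic or elliptic of infinite order.
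\item[(b)] If $Y$ is a subsurface with $\chi(Y)<0$ and elliptic ends, then $e(Y)\neq 0$.
\item[(c)] The restriction of $\rho$ to each component of the complement of an elliptic curve is generic in its own space $\Rcal$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) It suffices to show that the fibers of these $N$ functions have dimension at most $N$. Stratify a fiber according to the types of the restrictions to the curves and to the pants. On a stratum, let $T$ be the number of curves with trivial monodromy. For a pair of pants $Q$, let $\mu_Q$ be the number of moduli of $\rho|_Q$ and $z_Q$ the dimension of its centralizer.

The gluings depend on $N+2T$ parameters. The product of the centralizers acts on them with finite stabilizers, because $e\neq 0$. So the stratum has dimension at most $N+2T-\sum_Q(z_Q-\mu_Q)$.

If $Q$ has no trivial end, then $\mu_Q=0$ unless $\rho|_Q$ is unipotent, in which case $\mu_Q=z_Q=1$. If $Q$ has one or three trivial ends, then $\mu_Q=0$ and $z_Q$ is $1$ or $3$ respectively. Thus $\sum_Q(z_Q-\mu_Q)\geq 2T$, as required.

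(b) If the complement of $Y$ consists of annuli, then $e(Y)=e$. Otherwise some curve occurs exactly once in $\pa Y$, and $e(Y)=0$ would give a relation among rotation numbers that contradicts (a).

(c) The class of $\rho$ depends semialgebraically on the rotation along the curve, on the restrictions and on one gluing rotation. These have at most $1$, $2N-2$ and $1$ independent parameters, so all three bounds are attained.
\end{proof}

\subsection{Surgeries}\label{sec:surgeries}

A {\it cone metric} is a metric of curvature $-1$ with finitely many conical points, whose angles outside $P$ lie in $2\pi\ZZ$. It comes with an equivariant developing map, and it is {\it positive} or {\it negative} as this map preserves or reverses the orientation. We regard the developing map as admissible, by collapsing small disks about the marked points. A {\it standard disk} is an embedded round disk which is smooth except possibly at its center.

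\begin{definition}
A representation is {\it geometric} if it is the monodromy of a positive cone metric.
\end{definition}

We use four constructions.

(S1) {\it Deformation.} Triangulate a compact polygonal part of a cone metric by geodesic triangles, with all singular points among the vertices. Given a nearby representation, put the lifts of the marked points at the new centers and move the other vertices slightly and equivariantly. The triangles keep their orientation, so we get a nearby cone metric with the new monodromy. The angles outside $P$ lie in $2\pi\ZZ$, and so they do not change.

(S2) {\it Splitting.} In a standard disk of radius $\delta$ and angle $\theta>2\pi$, cut along two radii of length $\delta/2$ that form an angle $2\pi$, and close up each of the two sectors. This leaves a standard disk of radius $\delta/2$ and angle $\theta-2\pi$, and it creates a {\it simple} branch point, of angle $4\pi$. The monodromy is unchanged.

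(S3) {\it Joining.} Let $c$ be an elliptic curve, and suppose that $\rho$ is geometric on each component of $S\setminus c$. From the two conical points corresponding to $c$, draw short slits with the same developed image, and glue them crosswise. This shows that $\rho$ is geometric.

(S4) {\it Inserting a pair.} Let $D$ be a pair of angle $\a$ with $e(D)<0$, so that it is a doubled triangle $xpq$. Suppose that $\rho|_{S\setminus D}$ is the monodromy of a positive cone metric having at $x$ a standard disk of angle $2\pi\a$ and radius larger than the sides $xp$ and $xq$. Cut open along $pq$, the doubled triangle becomes a bigon which embeds in this disk compatibly with the developing maps. Remove the bigon and glue its two sides together. The new angles are $2\pi r_p$ and $2\pi r_q$, and $\rho$ is geometric.

\subsection{Assigning the angles}

\begin{proposition}[Collecting the branch points]\label{prop:angles}
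Let $\rho\in\Rcal$ be generic and geometric. Choose positive angles congruent to $2\pi r_i$ modulo $2\pi$ at the points $p_i$, and positive angles in $2\pi\ZZ$ at finitely many other points, for which the Gauss-Bonnet formula gives area $2\pi e$. Then $\rho$ is the monodromy of a positive cone metric with exactly these angles.
\end{proposition}

\begin{proof}
By (S2) we may start with angles $2\pi r_i$ at $P$ and with simple branch points elsewhere. By Gauss-Bonnet, it is enough to show that a simple branch point $b\notin P$ can be merged into any other point $p$, without changing the monodromy or the remaining angles.

Call {\it special} the point $p$, the points of $P$ and the branch points other than $b$. Moving the unmarked special points slightly, we may assume that their developed images are fixed by no nontrivial element of the image of $\rho$, and differ from the developed images of the other special points.

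A {\it step of size $\tau$} is a modification of the metric inside the ball of radius $\tau$ about $b$, with the following properties. It keeps the monodromy, the angles and the developed images of the special points. It puts the new point $b$ in this ball. It decreases $\dist(b,p)$ by at least $\tau/8$. Small steps always exist: in a standard disk about $b$, move the branch value in the direction of a shortest path to $p$.

Suppose that $b$ cannot be merged into $p$. Perform an infinite sequence of steps, each of size $\tau_j$ at least half of the supremum of the available sizes. Then $R_j=\sum_{i\geq j}\tau_i$ tends to zero.

{\it Localization.} At the $j$-th step, the distance to $b$ of a point outside the modified ball decreases by at most $\tau_j$. Hence all later steps take place in the ball of radius $R_j$ of the $j$-th metric. Moreover, for $j'\gg j$, the ball of radius $2R_{j'}$ of the $j'$-th metric lies in the ball of radius $3R_j/2$ of the $j$-th.

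A ball of radius $R\leq 1$ about $b$ has area $O(R^2)$, with a constant that depends only on the angles. By the coarea formula, some ball of radius in $[3R_j/2,2R_j]$ has boundary of length $O(R_j)$. Let $Y_j$ be its union with those complementary disks that contain at most one marked point. By \eqref{eq:short}, $Y_j$ has area $O(R_j)$.

Along a subsequence the $Y_j$ are nested, so eventually they are all isotopic to one subsurface $Y$. Its boundary curves have translation length zero, so they are elliptic, and $e(Y)=0$ by \eqref{eq:short}. By Lemma \ref{lemma:generic}(b), $Y$ is a disk with at most one marked point, or an annulus with elliptic core.

If $\rho|_Y$ is nontrivial, let $o\in\HH$ be its fixed point. Otherwise let $o$ be the intersection point of the convex hulls of the developed images of the $\pa Y_j$, which are nested by the maximum principle. Fix a representative $Y=Y_{j_0}$. In each later metric, the distance from $o$ of the developed image is a function $R$ on $Y$ with no interior local maximum. It follows that $R(b)\to 0$. After perturbing $\pa Y$, choose $\e>0$ smaller than the minimum of $R$ on $\pa Y$ and than its nonzero values at the special points of $Y$. This $\e$ does not depend on $j$.

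{\it A step of definite size.} Take $j$ large, so that $R(b)<\e/4$, and let $\Omega\subset Y$ be the component of $\{R<\e\}$ that contains $b$. If $R(b)=0$, then $\Omega$ is a standard disk about $b$ and there is a step of size $\e$.

Otherwise $b$ is the only saddle of $R$ in $\Omega$, and its two descending rays end at zeros $z_1,z_2$ of $R$, possibly equal. So $\Omega$ is obtained from the cones of radius $\e$ at $z_1$ and $z_2$ by slitting two radii from $R(b)$ to $\e$ and gluing the slits crosswise. In particular, $\Omega$ lies within distance $2\e$ of $b$.

Suppose $p\in\Omega$, say $p=z_1$. If $z_2=z_1$, then $\Omega$ is an annulus, and so is $Y$ by the maximum principle. Then $p$ is unmarked and develops to the center of an elliptic element, which we excluded. So $z_2\neq z_1$. The point $z_2$ is not special, by general position and because $Y$ has at most one marked point. Replacing the disk $\Omega$ by a standard disk merges $b$ into $p$, against our assumption.

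Thus $p\notin\Omega$. Let $y$ be the last point of $\overline\Omega$ on a shortest path from $b$ to $p$. Shorten the slits so that $R(b)=\e/2$, and reglue $\Omega$ after a rotation about $o$ so that an ascending ray from $b$ ends at $y$. The monodromy is preserved, because $\rho|_Y$ commutes with this rotation, and $\dist(b,p)$ decreases by at least $\e/4$. This is a step of size $2\e$.

So steps of size at least $\e$ are available for all large $j$, which contradicts $\tau_j\to 0$.
\end{proof}

\section{Curves with elliptic monodromy}\label{sec:elliptic}

This section and the next one prove the following statement.

\begin{theorem}[Existence of a cone metric]\label{thm:geometric}
If $e>0$, every generic $\rho\in\Rcal(S,r,e)$ is geometric.
\end{theorem}

We argue by induction on $N$. For $N=0$ the metric is a doubled triangle. So let $N>0$ and assume the theorem for smaller values. By reflection, generic representations with smaller $N$ and negative Euler number are monodromies of negative cone metrics.

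Suppose, for a contradiction, that the set $\Ncal\subset\Rcal$ of generic non-geometric points is nonempty, and let $\Bcal$ be its closure. Both sets are invariant under Dehn twists. To exclude an open condition on $\Bcal$, it is enough to exclude it on $\Ncal$.

\subsection{Twist flows}

For an elliptic curve $c$, let $\Phi^c_\varphi(\rho)$ be obtained by regluing along $c$ with the rotation of angle $\varphi$ about the center of $\rho(c)$. Up to a constant, $\Phi^c$ is the Hamiltonian flow of the rotation number of $c$ for the Goldman symplectic form on $\Rcal$ (see \cite{Go86} \cite{GHJW}).

\begin{lemma}[First properties of $\Bcal$]\label{lemma:first}
Let $\rho\in\Bcal$ and let $c$ be an elliptic curve.
\begin{itemize}
\item[(a)] $\Phi^c_\varphi(\rho)\in\Bcal$ for all $\varphi$.
\item[(b)] The curve $c$ separates $S$, and its sides do not both have positive Euler number.
\end{itemize}
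\end{lemma}

\begin{proof}
We may assume $\rho\in\Ncal$. Since $\rho(c)$ has infinite order, the iterates of $\rho$ under the Dehn twist along $c$ are dense in its $\Phi^c$-orbit. This gives (a). If (b) failed, then $\rho$ would be geometric by Lemma \ref{lemma:generic}(c), the induction hypothesis and (S3).
\end{proof}

\subsection{Shrinking a pair}

Let $D$ be a pair with marked points $p,q$, elliptic boundary $d$ and angle $\a$. Let $M$ be a pair of pants on the other side of $d$, with further ends $t$ and $s$. The monodromy of $\Sigma=D\cup M$ has standard generators with $g_pg_qg_tg_s=1$. The element $g_pg_q$ represents $d$, and $g_qg_t$ represents a curve $d'$ that crosses $d$ twice.

We work in $\SU(1,1)$, with $\rho(d)$ diagonal, and we denote by $(A(g),B(g))$ the first row of a matrix $g$. Thus $|A|^2-|B|^2=1$, and $B(g)=0$ if and only if $g$ fixes the center of $d$. If $h_\varphi$ is the conjugate of $h$ by the rotation of angle $\varphi$, then
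\begin{equation}\label{eq:trace}
\tfrac12\tr(gh_\varphi)=\RE\big(A(g)A(h)\big)+\RE\big(e^{-i\varphi}B(g)\overline{B(h)}\big).
\end{equation}
Note also that $A(g)$ is determined by $\tr(g)$, $\tr(\rho(d)g)$ and $\a$.

Given $\a_1\in(\a,\a_{\max}]$, consider the classes of representations of $\pi_1(\Sigma)$ with the same peripheral classes as $\rho$, and with $D$ of the same sign and of angle in $[\a,\a_1]$. Let $\Fcal$ be the connected component of this set that contains $\rho|_\Sigma$. It is compact by the last observation.

\begin{lemma}[Shrinking a pair]\label{lemma:shrink}
Let $\rho\in\Ncal$. Suppose that, throughout $\Fcal$, the curve $d'$ is elliptic and $B(g_t)\neq 0$. Then $\a_1<\a_{\max}$, and $\Bcal$ contains a representation for which $D$ has angle $\a_1$.
\end{lemma}

\begin{proof}
Consider the points of $\Bcal$ that restrict to an element of $\Fcal$ on $\Sigma$ and to a conjugate of $\rho$ on each component of $S\setminus\Sigma$. They form a compact set modulo Dehn twists along $\pa\Sigma$, so the angle of $D$ attains a maximum on them.

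Suppose that this maximum is less than $\a_1$. Then $B(g_q)\neq0$, and by \eqref{eq:trace} the trace of $d'$ is not constant along $\Phi^d$. So the Poisson bracket of the traces of $d$ and $d'$ is nonzero at some point of the orbit. There the flow $\Phi^{d'}$, run in the appropriate direction, increases the angle. This contradicts Lemma \ref{lemma:first}(a). Hence some $\rho_0\in\Bcal$ has angle $\a_1$.

Suppose now that $\a_1=\a_{\max}$. Then $\rho_0$ lies in the locus $L$ where $g_p$ and $g_q$ have the same center. This is a submanifold of codimension $2$: it is the space $\Rcal$ of the surface in which $D$ is replaced by one marked point.

Since $B(g_t)\neq0$, the center of $d'$ differs from that of $d$. So $\Phi^{d'}$ moves the center of $g_q$ away from that of $g_p$ with nonzero velocity. The conjugate of this flow by $\Phi^d_{\pi/2}$ does so in the orthogonal direction. Therefore
\[
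(\sigma,\varphi,\psi)\longmapsto \Phi^d_{\pi/2}\,\Phi^{d'}_\psi\,\Phi^d_{-\pi/2}\,\Phi^{d'}_\varphi(\sigma)
\]
is a local diffeomorphism from $L\times\mathrm{SO}(2)^2$ to $\Rcal$ near $(\rho_0,0,0)$. It is semialgebraic over $K$. Taking the preimage of a point of $\Ncal$, we find $\sigma\in L\cap\Bcal$ which is generic in $L$.

By induction, $\sigma|_{S\setminus D}$ is geometric. By (S2) and (S1), so is $\rho'|_{S\setminus D}$ for every $\rho'$ near $\sigma$, with a standard disk of fixed radius and of angle less than $2\pi$ at the new marked point. Take $\rho'\in\Ncal$ close to $\sigma$, so that its doubled triangle $D$ is very small. Then $\rho'$ is geometric, by (S3) if $e(D)>0$ and by (S4) if $e(D)<0$. This is a contradiction.
\end{proof}

\begin{corollary}[No large definite subsurface]\label{cor:definite}
For $\rho\in\Bcal$, no four-holed sphere with two marked points among its ends is definite. In particular, no disk with at least three marked points is definite.
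\end{corollary}

\begin{proof}
Definiteness is an open condition, so assume $\rho\in\Ncal$. Write the four-holed sphere as $D\cup M$ and take $\a_1=\a_{\max}$. Throughout $\Fcal$, the curve $d'$ is elliptic by Theorem \ref{thm:definite}. Moreover $B(g_t)\neq 0$, because $|e(M)|$ increases as $|e(D)|$ decreases. This contradicts Lemma \ref{lemma:shrink}.
\end{proof}

\subsection{Long loops}

Let $d$ be a separating elliptic curve with rotation number $\a$, and keep $\rho(d)$ diagonal. An essential arc in a side of $d$ cuts $d$ into two simple loops. We call them {\it complementary loops} of that side, and we identify loops with their monodromies, so that $g'=g^{-1}\rho(d)^{\pm1}$. If $g$ and $h$ are loops of opposite sides, then $gh$ represents a simple closed curve, possibly after conjugating $g$ by $\rho(d)$.

A sequence of loops $g_j$ is {\it long} if $|B(g_j)|\to\infty$, and {\it far} if moreover $\tr(g_j)$ is bounded. For a far sequence, modulo $\pi$,
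\begin{equation}\label{eq:args}
\arg A(g_j)\to\frac\pi2,\qquad \arg A(g'_j)\to\frac\pi2\pm\pi\a .
\end{equation}
By \eqref{eq:trace} we have the following criterion.

(C) {\it Let $g,h$ be loops of opposite sides. If $\arg A(g)+\arg A(h)$ is bounded away from $\pi\ZZ$ and $|B(g)|,|B(h)|$ are large enough, then $gh_\varphi$ is elliptic for an open interval of angles $\varphi$.}

Far sequences are produced by Dehn twists. Take a lasso $g$ whose tail crosses a curve $m$ once and whose head is disjoint from $m$. Then the $m^jgm^{-j}$ are loops. They form a far sequence if $g$ is elliptic and $m$ is hyperbolic or parabolic. They also do, for $j\to+\infty$ or for $j\to-\infty$, if $m$ is hyperbolic and does not commute with $g$.

In particular, by Theorem \ref{thm:definite}, a planar side that is not definite and has nonzero Euler number contains far lassos about a marked point. By \eqref{eq:args} their complementary loops are hyperbolic. So such a side has the following property.

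(H) {\it It contains a hyperbolic curve that encloses all its marked points but one.}

\begin{lemma}[Interior points of $\Bcal$]\label{lemma:interior}
Let $g(S)=0$ and $\rho\in\Bcal$. If both sides of an elliptic curve $d$ satisfy (H), then $\rho$ is an interior point of $\Bcal$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:first}(a), near $\rho$ the set $\Bcal$ is invariant under the local Hamiltonian flows of $\a$ and of every function $\tr(gh_\varphi)$ whose value at $\rho$ lies in $(-2,2)$. It is enough to show that a first-order deformation $\delta$ that annihilates all these functions is trivial. Since $\delta\a=0$, we normalize it so that $\delta\rho(d)=0$.

On one side choose lassos $g_1,\dots,g_k$ about the marked points, with product $\rho(d)$, such that $m=g_2\cdots g_k$ is hyperbolic. Consider the loops $g=m^jg_im^{-j}$ with $i\geq 2$ and $j$ large, and the analogous loops $h$ of the other side. By \eqref{eq:args}, criterion (C) applies to $g$ and $h'$. The numbers $B(h')$ and $B(h)$ differ by a factor that depends only on $\a$. So \eqref{eq:trace} gives
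\begin{equation}\label{eq:product}
\delta\big(B(g)\overline{B(h)}\big)=0 .
\end{equation}
Fixing $h$, we get $\delta B(g)=cB(g)$ with $c$ independent of $i$ and $j$. After subtracting an infinitesimal conjugation of this side by a rotation, we may take $c$ real.

Let $X_i\in\mathfrak{su}(1,1)$ be the unit timelike generator of $g_i$, so that $B(g)$ is a constant multiple of $B(\mathrm{Ad}_m^jX_i)$. Decompose
\[
\mathrm{Ad}_m^jX_i=\mu^jX_i^++X_i^0+\mu^{-j}X_i^-,
\]
where $\mu>1$ and $X_i^\pm$ are nonzero null vectors. Since the functions $j\mu^j$, $\mu^j$, $1$, $\mu^{-j}$, $j\mu^{-j}$ are linearly independent for large $j$, we get $\delta\mu=0$ and $\delta B(X_i^*)=cB(X_i^*)$ for $*=+,0,-$.

A null vector is locally determined by its entry $B$, so $\delta X_i^\pm=cX_i^\pm$. Thus the fixed points of $m$ do not move, and $\delta m=0$. Then $X_i^0$ stays on a fixed spacelike line, on which $B$ is injective, so $\delta X_i^0=cX_i^0$. Hence $\delta X_i=cX_i$, and $c=0$ because $X_i$ has unit norm. So $g_2,\dots,g_k$ and $g_1=\rho(d)m^{-1}$ do not move.

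We conclude that on each side $\delta$ is an infinitesimal conjugation by a rotation. By \eqref{eq:product} the two rotations agree, so $\delta$ is trivial.
\end{proof}

\subsection{Only pairs occur}

\begin{proposition}[Elliptic curves bound pairs]\label{prop:pairs}
For $\rho\in\Bcal$, every elliptic curve bounds a pair.
\end{proposition}

\begin{proof}
Suppose that an elliptic curve $d$ does not bound a pair. We may assume $\rho\in\Ncal$. By Lemma \ref{lemma:first}(b), $d$ separates and all non-separating curves are hyperbolic.

{\it Positive genus.} Suppose first that both sides are one-holed tori without marked points. Their Euler numbers are less than $1$ by Theorem \ref{thm:mondello}, and their sum $e$ is a positive integer. So both are positive, against Lemma \ref{lemma:first}(b).

In all other cases we can name the sides $Y_1$, $Y_2$ so that $Y_2$ has positive genus and $Y_1$ is of one of three types, each of which has a far sequence $g_j$.
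\begin{itemize}
\item $Y_1$ is planar. Then it is not definite, by Corollary \ref{cor:definite}.
\item $Y_1$ has positive genus and a marked point. Twist a lasso about this point along a non-separating curve.
\item $Y_1$ has genus at least two. Twist a lasso about a curve in one handle along a curve in another handle. The two do not commute, by Lemma \ref{lemma:generic}(a).
\end{itemize}
In a handle of $Y_2$ with generators $a,b$, the non-separating loops $h_j=ba^j$ form a long sequence. Along a subsequence $\arg A(h_j)$ converges. The two limits in \eqref{eq:args} differ modulo $\pi$, so (C) applies to $(g_j,h_j)$ or to $(g_j',h_j)$. Hence some $\Phi^d_\varphi(\rho)\in\Bcal$ has a non-separating elliptic curve, which is a contradiction.

{\it Genus zero.} Consider all $\rho\in\Bcal$ and all elliptic curves $d$ with at least three marked points on each side, such that one side $W$ has $e(W)<0$. There is at least one such choice. Call $Z$ the other side and $\a$ the rotation number of $d$ as an end of $Z$. The quantity
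\[
v=e(W)+1-\a=-\chi(W)-\sum_{p_i\in W}r_i-m^+(W)
\]
takes finitely many values. Choose $\rho$ and $d$ that maximize it.

Let $\Ecal\subset\Rcal$ be the open set where $d$ is elliptic, $e(W)<0$ and $v$ has this value. The integers $m^\pm(Z)$, $m^\pm(W)$ are constant on $\Ecal$, and they are non-negative by Corollary \ref{cor:definite}. By Theorem \ref{thm:mondello}, applied to the two sides, $\a$ maps $\Ecal$ onto the interval $(0,\min\{1,1-v\})$ with connected fibers. It is a submersion, because its Hamiltonian field $\Phi^d$ does not vanish. So $\Ecal$ is connected. Both sides satisfy (H) throughout $\Ecal$, hence $\Ecal\subset\Bcal$ by Lemma \ref{lemma:interior}.

Suppose $v>0$. Take a curve $m\subset W$ as in (H). The pants between $m$ and $d$ is generated by two rotations. By adjusting the distance between their centers, we can move $\a$ to $1-v$ without changing the representation inside $m$. Now $e(W)=0$. Complete this with any representation of $Z$ with the given value of $m^+(Z)$. The function $\a$ is a submersion at the resulting point $\rho_*$, so $\rho_*\in\overline\Ecal\subset\Bcal$. By Lemma \ref{lemma:interior}, $\Bcal$ contains nearby points with $\a>1-v$. For these, both sides have positive Euler number, against Lemma \ref{lemma:first}(b).

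Thus $v\leq0$, and $\a$ can be taken close to $1$. Pick marked points $p\in Z$ and $q\in W$. Write $Z=Z'\cup M_p$ and $W=W'\cup M_q$, where $M_p$ and $M_q$ are pants adjacent to $d$ that contain $p$ and $q$ respectively.

There is a point of $\Ecal$ for which $M_p\cup M_q$ has monodromy in a group of rotations about one point. Indeed, this requires $Z'$ to have Euler number $e(Z)$ and a boundary end of rotation number $\a+r_p-1\in(0,1)$. Then $m^+(Z')=m^+(Z)\geq0$, so Theorem \ref{thm:mondello} provides such a representation. The case of $W'$ is symmetric.

At this point of $\Ecal$, the disks $W'$, $W\cup M_p$ and the disk obtained by adding $p$ to $W'$ all have Euler number $e(W)$. The corresponding values of $\a$ are, respectively,
\[
\a-r_q,\qquad \a+r_p-1,\qquad \a+r_p-r_q \pmod 1 .
\]
If $W$ has at least four marked points, the first disk has a larger value of $v$. If $Z$ has at least four, the second one does. If both have three and we can choose $r_p\neq r_q$, the third one does, for $\a$ close to $1$.

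In the remaining case $n=6$, all $r_i$ are equal to some $r$, and $m^+(Z)=m^+(W)=0$. Then $v=2-3r\leq0$ and $e=3-6r>0$, which is impossible.
\end{proof}

\section{Folded metrics}\label{sec:folded}

Let $a$ be the infimum of $\Area(u)$ over all $\rho\in\Ncal$ and all admissible maps $u$ for $\rho$. A sequence $(\rho_k,u_k)$ with $\rho_k\in\Ncal$ is {\it minimizing} if $\Area(u_k)\to a$. A sequence of closed curves is {\it short} if the lengths of their images under $u_k$ tend to zero. We pass to subsequences, change markings and conjugate without further notice.

\subsection{Short elliptic curves}

Recall that conformal structures on $(S,P)$ subconverge to a stable nodal curve. By the Schwarz lemma, equivariant holomorphic maps subconverge on each component of this curve, with its nodes and marked points removed.

A nonconstant equivariant holomorphic map $u$ on a punctured disk induces a metric with a conical point or a cusp. Indeed, its monodromy is not hyperbolic, by the Schwarz lemma. If it is a rotation of angle $2\pi\beta$, with $0\leq\beta<1$, then $z^{-\beta}u$ extends holomorphically in the disk model. If it is parabolic, then $\exp(2\pi iu)$ extends in a suitable half-plane model.

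\begin{proposition}[Short elliptic curves have small angle]\label{prop:short}
Let $(\rho_k,u_k)$ be minimizing and let $d_k$ be short elliptic curves. Then $d_k$ bounds a pair whose angle tends to zero.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:pairs}, $d=d_k$ bounds a pair $D$. Let $Z$ be the other side. For a point of $\Ncal$ at which $d$ is elliptic, the two sides have Euler numbers of opposite signs, so the positive one exceeds $e$. By induction both sides carry cone metrics, of these signs. Joining them at their conical points $x$ gives an admissible map. Hence
\begin{equation}\label{eq:node}
a\leq 2\pi\big(|e(D)|+|e(Z)|\big).
\end{equation}
By continuity this holds at every point of $\Bcal$ where $d$ is elliptic. By \eqref{eq:short}, the right-hand side tends to $a$ along our sequence.

Suppose that the angles $\a_k$ of $D$ tend to a positive limit. Take the conformal limit of the cone metrics on $Z$, with $x$ as a marked point.

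{\it Case 1: the limit map is nonconstant on the component of $x$.} For a fixed small $\delta$, the component containing $x$ of the preimage of the $\delta$-ball about the center of $d$ is a disk with round boundary. Replace it by a standard disk and apply (S2) a bounded number of times. Now $Z$ has at $x$ a standard disk of angle $2\pi\a_k$ and of fixed radius.

If $e(D)\to0$, then $D$ is the negative side and its diameter tends to zero. So $\rho_k$ is geometric by (S4), which is false. Otherwise $D$ also has a standard disk of fixed radius at $x$. Remove equal disks from $D$ and $Z$ and glue their boundaries. The area decreases by a fixed amount and falls below $a$, which is impossible.

{\it Case 2: the limit map is constant on the component of $x$.} Then $Z$ contains a pair of pants $M$, with ends $d,t,s$, whose generators move the center of $d$ by $o(1)$. In particular $e(M)\to0$.

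Suppose that $t$ and $s$ are both elliptic. If they are both marked points, then $Z=M$ is a negative pair of vanishing diameter, and (S4) inserts it in $D$. Otherwise, by Proposition \ref{prop:pairs}, $S$ is the union of $M$ and two or three pairs. By Corollary \ref{cor:definite} they all have the sign opposite to that of $M$. If they are negative, then $e\leq e(M)\to0$. If they are positive, each has Euler number larger than $e$, so that $e\geq 2e-o(1)$. Both alternatives are absurd.

So we may assume that $t$ is hyperbolic. Then $g_t\to 1$, because it almost fixes the center of $d$. Fix a small $\eta>0$ and put $\a_1=\min\{\a_k+\eta,\a_{\max}\}$. The entry $A(g_t)$ is determined continuously by $\tr(g_t)$, $\tr(g_s)$ and the angle. So for small $\eta$ and large $k$, throughout the family $\Fcal$ of Lemma \ref{lemma:shrink}, the element $g_t$ stays close to $1$, while $g_q$ stays in a compact set of rotations of fixed angle. Hence $g_qg_t$ is elliptic. Also $B(g_t)\neq0$, since $g_t$ is hyperbolic.

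Lemma \ref{lemma:shrink} then gives a point of $\Bcal$ where $|e(D)|$ is smaller by $\eta$. By Lemma \ref{lemma:first}(b), $|e(Z)|$ is smaller by $\eta$ too. This contradicts \eqref{eq:node} for large $k$.
\end{proof}

In particular, {\it the monodromy of a short curve tends to the identity} once we conjugate so that the image of its base point stays bounded.

\subsection{Folds and blocks}

Let $g$ be hyperbolic, or a rotation by a nonzero angle in $(-\pi,\pi)$, and let $g^t$ be the corresponding one-parameter group. In the first case let $C_g=\HH/\langle g\rangle$. In the second let $C_g$ be the cone whose angle $\theta$ is the absolute value of the rotation angle, with its apex removed.

The {\it level} $s_g$ is the signed distance from the axis, or plus or minus the distance from the center. The sign is chosen so that $s_g$ increases to the left of the orbits of $g^t$. The level circles of the annulus $C_g$ have length $\ell\cosh s$, where $\ell$ is the translation length, or $\theta\sinh|s|$. So the area between two of them is at least the difference of their lengths, minus $\theta$ in the elliptic case.

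\begin{definition}
A {\it folded metric} for $\rho$ is an admissible map together with finitely many disjoint curves, possibly parallel, called {\it folds}, such that:
\begin{itemize}
\item on each complementary piece the map develops a positive or a negative cone metric;
\item the two sides of a fold $f$ have opposite signs;
\item a collar on either side of $f$ is mapped isometrically onto a collar of a level circle of $C_{\rho(f)}$.
\end{itemize}
We orient $f$ with its positive side on the left, and we call {\it level of $f$} the level of its image. A {\it tight sequence} is a minimizing sequence of folded metrics with a constant number of folds, all short.
\end{definition}

Both collars of a fold are mapped to the side of higher levels. Two folded metrics for $\rho$ have the {\it same pattern} if their folds are isotopic and their signs agree. Applying \eqref{eq:euler} to each piece gives the following.

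(A) {\it Within a pattern, the area depends only on the levels of the folds. Raising one level decreases the area by twice the area of $C_{\rho(f)}$ between the two levels.}

A {\it block} on a subsurface $Y$ is a positive or negative cone metric on its interior, with monodromy $\rho|_Y$, whose end at each boundary curve $c$ develops isometrically onto a half-annulus of $C_{\rho(c)}$. If $Y$ lies on the left of $c$, this half-annulus is $\{s<\sigma\}$ for a positive block and $\{s>\sigma\}$ for a negative one. We say that the end {\it starts at} $\sigma$.

\begin{lemma}[Construction of blocks]\label{lemma:blocks}
Let $\rho_k|_Y$ converge to $\rho_\infty$, and suppose that each boundary curve is hyperbolic, or elliptic with rotation angle tending to zero. Call {\it limit center} a limit of centers of boundary curves. The following blocks exist along a subsequence.
\begin{itemize}
\item[(a)] Let $Y$ be a pair of pants without marked points, let $\rho_\infty$ be trivial and let $y\in\HH$ not be a limit center. There are blocks of both signs whose ends start within $o(1)$ of the levels of $y$.
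\item[(b)] The same holds if $Y$ is a pair with hyperbolic boundary and $y$ is fixed by $\rho_\infty$.
\item[(c)] Let $\rho_\infty$ be the monodromy of a cone metric whose boundary ends are cusps or conical points of angle in $2\pi\ZZ$. There are blocks of the same sign with the following ends. At a cusp, the end starts within $o(1)$ of a fixed horocycle. At a conical point, it starts within $o(1)$ of the level of any prescribed point $y$ which is close to the image of the apex and is not a limit center.
\end{itemize}
\end{lemma}

\begin{proof}
An embedded essential closed polygon in $C_g$ bounds two half-annuli, one on each side. The projection of a short segment $[y,gy]$ is such a polygon.

(a) Let the generators satisfy $a_1a_2a_3=1$, numbered so that $a_3$ moves $y$ the most. The triangle $y,\,a_1y,\,a_1a_2y$ has angle at least $\pi/3-o(1)$ at $a_1y$. Consider the $a_1a_2$-invariant polygonal line through these three points. Since $a_1,a_2\to1$, its sides alternate, up to $o(1)$, between two directions that form an angle at most $2\pi/3$. So it is monotone along their bisector.

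After rescaling, $C_{a_1a_2}$ is almost a flat cylinder near $y$, hence the line projects to an embedded polygon. Now take the figure eight formed by the loops $[y,a_1y]$ and $[y,a_2y]$. Attach a half-annulus along each of its three boundary cycles, all on the right or all on the left. The angle at the vertex is a positive multiple of $2\pi$, so we get a block of either sign.

(b) Here $r_p+r_q=1$. The boundary of a neighbourhood of the segment joining the two centers develops to a polygonal line. Its sides are equal and short, and its turning angles are alternately $\pm(\pi-2\pi r_p)$. As in (a), it projects to an embedded polygon, and we attach either half-annulus.

(c) Truncate the ends along polygons inscribed in horocycles or in small circles, and apply (S1). At a cusp, the deformed polygon is transverse to the gradient of the level. So it embeds in $C_g$, and we attach a half-annulus.

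At a conical end, the monodromy $g$ tends to $1$. The deformed polygon has vertices $z_0,\dots,z_l=gz_0$, which wind around $y$. Add the triangles $yz_iz_{i+1}$ and the thin triangle with vertices $y,\,z_l,\,gy$. The direction from $y$ to $gy$ converges along a subsequence, so we can choose the initial vertex $z_0$ so that the thin triangle has the same orientation as the others. The new boundary is the loop $[y,gy]$, along which we attach a half-annulus.
\end{proof}

\subsection{Degenerations}

Call a minimizing sequence {\it convergent} if there are conformal structures converging to a stable curve such that, on each component, $u_k$ converges smoothly on compact sets to a constant, holomorphic or anti-holomorphic map. A component with nonconstant limit is {\it thick}. It carries a cone metric, possibly with cusps, and so it has a sign.

\begin{lemma}[Existence of convergent sequences]\label{lemma:convergent}
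There exists a convergent sequence. Moreover, every tight sequence has a subsequence that becomes convergent after lowering its folds by $o(1)$, with all folds in the annuli that degenerate to nodes.
\end{lemma}

\begin{proof}
Take a smooth minimizing sequence. Give $S$ the conformal structure of the pull-back metric plus a very small multiple of a fixed metric. Then the energy $\frac12\int|du_k|^2$ tends to $a$. Pass to a stable limit. On compact subsurfaces exhausting its components, replace $u_k$ by the equivariant harmonic map with the same boundary values (see \cite{KS}, or \cite{Do} if there is no boundary). The energy does not increase and it bounds the area, so the sequence is still minimizing.

By the interior estimates for harmonic maps to $\HH$, the maps converge on each component to a harmonic map. If its Hopf differential were nonzero, a change of conformal structure in a disk would decrease the energy by a fixed amount. The area would then fall below $a$. So the limit is constant, holomorphic or anti-holomorphic.

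For a tight sequence, lower each fold by inserting equal annuli of $C_{\rho(f)}$ on its two sides. Since the folds are short, and by Proposition \ref{prop:short}, these annuli can have width tending to zero and modulus tending to infinity. In the induced conformal structures the folds then degenerate to nodes. Away from them the maps are holomorphic or anti-holomorphic.
\end{proof}

We now attach a graph with signs to a convergent sequence.

\subsubsection{Necks}
Choose compact {\it cores} that exhaust the components so slowly that $u_k$ is $C^1$-close to its limit on them, and their boundary circles are short. The annuli between cores are the {\it necks}. By Proposition \ref{prop:short}, the end of a thick component at a neck is a cusp or a conical point of angle in $2\pi\ZZ$.

On each side of a neck choose a {\it base point} in the image of the boundary circle. The {\it height} of the neck is the limit, in $[-\infty,+\infty]$, of the level of the left base point minus that of the right one. It does not depend on the orientation of the neck.

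An elliptic neck bounds a pair $D$ with $|e(D)|\to\a_{\max}>0$. By \eqref{eq:short}, $D$ is a thick component with the sign of $e(D)$, and by Gauss-Bonnet its end is a cusp. We let the core of $D$ grow more slowly than the core on the other side, so that its base point is much farther from the center. Then the height is infinite and has the sign of $D$.

\subsubsection{Clusters}
Join the cores of the constant components along the necks of height zero between them. We call {\it clusters} the resulting subsurfaces.

Such a neck is hyperbolic. After twisting suitably many times, some arc across it has endpoints whose images are $o(1)$ apart. Map this arc to a segment and fill in the rest of the neck by coning. This keeps the sequence minimizing. In the marking given by the cores and these arcs, every fixed closed curve of a cluster is now short. Moreover, all the base points of a cluster agree up to $o(1)$ with a single point $y$.

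\begin{lemma}[Shape of clusters]\label{lemma:clusters}
A cluster is either a pair with hyperbolic boundary whose limit monodromy fixes $y$, or a planar surface without marked points whose monodromy tends to the trivial representation.
\end{lemma}

\begin{proof}
The limit monodromy fixes $y$. Since $e\neq0$, a cluster is not the whole $S$. Suppose that it contains a marked point and is not a pair. Then it contains a pair of pants with exactly one marked point. The other two ends have monodromy tending to $1$, by Proposition \ref{prop:short}, and this is impossible.

Suppose that it contains a one-holed torus $T$. If $\pa T$ is elliptic, it bounds a pair $D$ of angle $\a\to0$. Since $e(T)\to0$, the pair is positive and $e(T)=\a>0$, against Lemma \ref{lemma:first}(b). So $\pa T$ is hyperbolic, and the commutator of the generators has trace slightly larger than $2$. Goldman \cite{Go03} proved that, if this trace lies in $(2,18)$, some non-separating curve of $T$ is not hyperbolic. This contradicts Lemmas \ref{lemma:generic}(a) and \ref{lemma:first}(b).
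\end{proof}

\subsubsection{Signs}
The {\it vertices} are the clusters and the {\it leaves}, namely the ends of thick components at necks. A leaf has the sign of its component. The {\it edges} are the necks not contained in clusters.

An edge of nonzero height is given the sign of its height. An edge of height zero has a leaf among its ends: we choose one and give the edge its sign.

A leaf is {\it defective} if its sign differs from that of its edge. A cluster is {\it defective} if it has edges of both signs. A {\it dividing curve} for a defective leaf is the core of its edge. For a defective cluster, it is a curve in the cluster, possibly parallel to a boundary component, that separates the positive edges from the negative ones. In both cases we orient it with the positive side on the left.

\begin{proposition}[Rebuilding]\label{prop:rebuild}
Given a convergent sequence, choose a dividing curve for each defective vertex. Along a subsequence, there is a tight sequence with the same monodromies whose folds are exactly these oriented curves. Moreover, for some $\eta>0$, the level of each fold exceeds by at least $\eta$ the level of the base point of its vertex.
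\end{proposition}

\begin{proof}
Normalize the level functions to vanish at a base point. Near that point they converge to a signed distance from a geodesic, to a Busemann function or, for an elliptic neck, possibly to plus or minus the distance from a point. For a hyperbolic curve the limit has no local extremum. An elliptic dividing curve has on one side a pair of small angle, carrying its own sign. Its monodromy is therefore a small clockwise rotation, and its level is plus the distance from the center. So in this case the limit has no local maximum.

We move the base points three times, by amounts that do not depend on $k$. Each move is so small that the strict inequalities already obtained persist.
\begin{itemize}
\item[(1)] For each edge of height zero, move the base point of the leaf that gave it its sign, so that the height becomes nonzero of that sign. This leaf is not defective.
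\item[(2)] For each defective vertex, move the base point so as to raise its level with respect to the dividing curve.
\item[(3)] Cut each planar cluster without marked points into pants, along its dividing curve, if any, and along further curves. The inner curves are hyperbolic by Proposition \ref{prop:pairs}. Give each pair of pants the sign of the edges on its side of the dividing curve, or the common sign of the edges if the cluster is not defective. The dual graph is a tree. Proceeding from a root, give each pair of pants its own base point, so that every inner curve other than the dividing one has nonzero height, with the sign of the two adjacent pants.
\end{itemize}
We also arrange that no base point is a limit center. A cluster which is a pair is not moved, and takes the sign of its edge.

Apply Lemma \ref{lemma:blocks} to all these pants and pairs and to the thick components. At a cusp, we regard the end as starting at the level of its base point.

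For each edge, take the annulus of $C_g$ between the levels of its two base points, with the sign of the edge. A block of the same sign has an end that overlaps this annulus, and we glue the two along a level circle. A block of the opposite sign has an end that points away from the annulus. In that case we prolong the annulus by $o(1)$, just beyond the level where this end starts, truncate the block there and glue along a fold.

Inner curves of clusters are treated in the same way. At an inner dividing curve the two ends point in the same direction, and we fold them together just below the lower of their starting levels.

The result is a folded metric for $\rho_k$ with the required folds. Their levels satisfy the stated inequality by (2). All the gluing circles are short. So, by \eqref{eq:short}, each truncated block $Y$ has area $2\pi|e(Y)|+o(1)$ and each annulus has area $o(1)$. Only the thick components contribute in the limit, and \eqref{eq:short} for $u_k$ bounds their total contribution by $a$. Hence the new sequence is tight.
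\end{proof}

\subsection{Removing the folds}

\begin{proof}[Proof of Theorem \ref{thm:geometric}]
By Lemma \ref{lemma:convergent} and Proposition \ref{prop:rebuild}, tight sequences exist. Choose one with the least number $\nu$ of folds. A folded metric without folds is a cone metric, and it is positive because $e>0$. Since $\rho_k\in\Ncal$, we have $\nu\geq1$.

For each $k$, consider the folded metrics for $\rho_k$ with the same pattern as the given one, and with no fold at a lower level. By (A) their levels are bounded above. Choose one for which the sum of the levels is within $1/k$ of its supremum. Its area lies between $a$ and the previous area. So, by (A), the lengths of the folds have increased by $o(1)$, and the new sequence is tight. Make it convergent by Lemma \ref{lemma:convergent}. This changes the levels by $o(1)$.

The folds cut each neck into annuli on which the map is holomorphic or anti-holomorphic, and whose boundary circles are short. Consider such an annulus in a hyperbolic neck, and uniformize it as a flat cylinder. The pull-back of $\arctan\sinh s_g$ is harmonic. Its mean over parallel circles is affine, with slope proportional to the translation length. It increases to the left if the annulus is positive, and to the right if it is negative. Hence
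\begin{equation}\label{eq:flux}
(\text{sign})\cdot(\text{left level}-\text{right level})\geq -o(1).
\end{equation}
Summing over the annuli, we see that a hyperbolic edge of nonzero height contains an annulus of its own sign. The same is true for elliptic edges and for edges of height zero: take the annulus adjacent to the leaf that determines the sign.

Choose one such annulus in each edge. These annuli and the thick cores separate the vertices into disjoint regions, which contain all the folds. The region of a defective vertex contains at least one fold, because the sign changes in it. On the other hand, by Proposition \ref{prop:rebuild} and the minimality of $\nu$, there are at least $\nu$ defective vertices. So each defective vertex has exactly one fold $f$ in its region, there are no other folds, and $f$ is a dividing curve.

We claim that the level of $f$ is at most the level of the base point of its vertex, plus $o(1)$. Indeed, $f$ is joined to a core of this vertex by an annulus without folds. If $f$ is hyperbolic, the claim is \eqref{eq:flux}. If $f$ is elliptic, its level $s$ is the distance from the center, as in the proof of Proposition \ref{prop:rebuild}. The pull-back of $\log\tanh(s/2)$ is subharmonic, so its mean over parallel circles is convex. This mean increases as we leave $f$, hence along the whole annulus, and the claim follows again.

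Now apply Proposition \ref{prop:rebuild} with these folds as dividing curves. We get folded metrics for $\rho_k$ with the same pattern, in which every fold is higher by at least $\eta-o(1)$. For large $k$ this contradicts the choice of the sum of the levels. Therefore $\Ncal$ is empty, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and its corollaries]
Forget the marked points whose angle lies in $2\pi\ZZ$. This does not change the Euler number, and it identifies $\Rep_\th$ with a space $\Rcal(S,r,e_\th)$ with $n'$ marked points. The hypothesis says that $\rho$ is generic. So $\rho$ is geometric by Theorem \ref{thm:geometric}, and Proposition \ref{prop:angles} provides a metric with the angles $\th_1,\dots,\th_n$.

The non-generic points form a countable union of proper algebraic subsets of a connected real-analytic manifold, so they have measure zero. The image of $\hol$ is open by (S1). This proves Corollary \ref{cor:measure}. Corollary \ref{cor:closed} is the case $\th_i=2\pi(m_i+1)$.
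\end{proof}

\end{document}
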